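\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\diam}{diam}

\title[Non-reversible stationary measures]{Non-reversible stationary measures for translation-invariant reversible spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

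\begin{document}

\begin{abstract}
We consider dynamics for Ising spins on $\Z^d$ that are translation-invariant, satisfy detailed balance for a finite-range Hamiltonian, and flip every spin at a rate bounded from below. They have short range, in the sense that the size and the diameter of an update have a finite $p$-th moment. For $p\geq4$, the entropy method of Holley and Stroock shows that a stationary measure is a Gibbs measure if it is shift-invariant or if $d\leq2$. We prove that this conclusion fails for general stationary measures in high dimensions, however large $p$ is. For a stack of three-dimensional plaquette models at low temperature, the dynamics with a non-reversible stationary measure are even dense. The irreversibility is sustained by metastable droplets that arrive from infinity and carry their destination in their shape.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
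\tableofcontents

\section{Introduction}

We study Markov processes on $\{-1,1\}^{\Z^d}$ with generators of the form
\begin{equation}\label{eq:generator}
 Lg(\sigma)=\sum_m L_mg(\sigma),\qquad
 L_mg(\sigma)=\sum_{\sigma'}c_m(\sigma,\sigma')\,[g(\sigma')-g(\sigma)],
\end{equation}
where each \emph{move} $m$ involves finitely many spins and is in detailed balance with a Hamiltonian $H$. Every Gibbs measure for $H$ is then reversible. A classical problem asks whether, for non-degenerate rates, there can be any other stationary measure. Holley \cite{Holley} excluded this among shift-invariant measures, and Holley and Stroock \cite{HS} excluded it altogether for $d\leq2$.

Non-reversible stationary measures were recently found for Ising dynamics on trees \cite{LT}, and for the critical Ornstein--Uhlenbeck process with quadratically growing conductances \cite{DKSW}. In both cases the medium itself is made to transmit influence from infinity. It is also shown in \cite{DKSW} that the phenomenon disappears for subquadratic growth, in every dimension. This suggests that a homogeneous short-range system on $\Z^d$ should only have Gibbsian stationary measures. We show that this is false. The picture is as follows.

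\begin{enumerate}[i.]
\item The theorems of Holley and of Holley and Stroock hold for all translation-invariant, non-degenerate dynamics whose updates have a finite fourth moment.
\item For every $p$ and every sufficiently large $d$ there is such a dynamics, with a finite $p$-th moment and a finite-range Hamiltonian, that has a stationary measure which is neither reversible nor Gibbs.
\item For this Hamiltonian, the example can be taken arbitrarily close to the usual Glauber dynamics, or to any other dynamics in the class.
\end{enumerate}

Item $i.$ is a routine adaptation of \cite{HS}. We include it to show that the counterexample lies within the scope of the classical theory. Items $ii.$ and $iii.$ are the contribution of this paper. We do not reach rates of strictly finite range: the example uses block updates of all sizes, at rates that decay like a high power of the size. See Question~\ref{question}.

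The mechanism is simple to describe. In the plaquette model, a cube of flipped spins stores free energy and decays extremely slowly. The spacings in a row of such cubes can encode a vector, which we call its address. We add reversible moves that replace such a row by a smaller one, displaced in the direction of its address. The rule is the same everywhere. Nevertheless, a sparse gas of large droplets whose addresses all point to the same region delivers a positive current to that region for all times. The difficulty is that a droplet is occasionally destroyed on its way. The energy it releases could build long-lived defects, which would in turn destroy further droplets. Most of the work goes into ruling out this feedback.

\subsection*{Organisation of the manuscript}
Section~\ref{sec:setting} contains the setting and the results, and Section~\ref{sec:literature} relates them to earlier work. In Section~\ref{sec:roadmap} we construct the dynamics and reduce the main theorem to two inequalities. These are proved in Sections~\ref{sec:static}--\ref{sec:entropy}. Item $i.$ is proved in Section~\ref{sec:HS}.

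\section{Setting and main results}\label{sec:setting}

\subsection{Short-range dynamics}
Let $H$ be a translation-invariant Hamiltonian of finite range. A \emph{move} $m$ consists of a finite set $T_m\subset\Z^d$ and rates $c_m(\sigma,\sigma')\geq0$. The rates vanish unless $\sigma=\sigma'$ off $T_m$, depend only on the spins in $T_m$, and satisfy
\[
 c_m(\sigma,\sigma')=c_m(\sigma',\sigma)\,\e^{-(H(\sigma')-H(\sigma))}.
\]
We write $c_m(\sigma)=\sum_{\sigma'}c_m(\sigma,\sigma')$ and $\norm{c_m}=\sup_\sigma c_m(\sigma)$. For a countable, shift-invariant family of moves with generator \eqref{eq:generator}, put
\[
 \norm{L}_p:=\sum_{m\colon 0\in T_m}\norm{c_m}\,\big(|T_m|+\diam T_m\big)^p .
\]
Let $\mathscr D_p(H)$ be the set of such families with $\norm{L}_p<\infty$. We say that $L$ has \emph{finite range} if the sum has finitely many terms. We call $L$ \emph{non-degenerate} if the rate $c(\sigma,\sigma^u):=\sum_mc_m(\sigma,\sigma^u)$ of flipping the single spin at $u$ is bounded away from zero.

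For $p\geq1$, every $L\in\mathscr D_p(H)$ satisfies the hypotheses of \cite[Theorem~I.3.9]{Liggett}. It therefore generates a Feller process, and $\nu$ is stationary if and only if $\nu(Lg)=0$ for all local $g$. If $L$ is non-degenerate, every reversible measure $\nu$ is a Gibbs measure for $H$. Indeed, testing reversibility on two cylinder events that differ only at $u$, and letting their base increase to $\Z^d$, gives $\int c(\sigma,\sigma^u)[g(\sigma^u)-g(\sigma)]\,\nu(\mathrm d\sigma)=0$ for local $g$. These are the single-site DLR equations.

The classical theorems take the following form.

\begin{prop}[Holley, Holley--Stroock]\label{prop:HS}
Let $L\in\mathscr D_4(H)$ be non-degenerate and let $\nu$ be stationary. If $d\leq2$, or if $\nu$ is shift-invariant, then $\nu$ is a Gibbs measure for $H$.
\end{prop}

\subsection{Non-reversible stationary measures}
Let $d=3+k$ and write sites as $(x,y)\in\Z^3\times\Z^k$. We call $\Z^3\times\{y\}$ the \emph{layer} $y$. For $\sigma\in\{-1,1\}^{\Z^3}$, let $J(\sigma)$ be the set of plaquettes (unit squares) on which the product of the four spins is $-1$. Our Hamiltonian describes non-interacting copies of the three-dimensional plaquette model:
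\begin{equation}\label{eq:H}
 H(\sigma)=\beta\sum_{y\in\Z^k}\big|J(\sigma(\cdot,y))\big| .
\end{equation}

\begin{theorem}[Stationary but not reversible]\label{thm:main}
For every integer $p\geq1$ there is $d_0=O(p^2)$ such that the following holds for $d\geq d_0$, $\beta\geq\beta_0(d)$ and the Hamiltonian \eqref{eq:H}. Let $L_0\in\mathscr D_p(H)$ have finite range and let $\varepsilon>0$. Then there is $L'\in\mathscr D_p(H)$ with $\norm{L'}_p<\varepsilon$ such that $L_0+L'$ is non-degenerate and has a stationary measure which is neither reversible nor a Gibbs measure for $H$.
\end{theorem}

One may take the single-site heat-bath dynamics for $L_0$. Moreover, any $L\in\mathscr D_p(H)$ has finite range after a family of moves of arbitrarily small norm is removed. The dynamics with a non-reversible stationary measure are therefore dense in $\mathscr D_p(H)$.

\begin{question}\label{question}
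Is there a translation-invariant, non-degenerate example of finite range? Our proof uses large updates for two purposes: to move droplets faster than they decay, and to remove large defects at a polynomial rate.
\end{question}

\section{Related literature}\label{sec:literature}

\subsection{Stationary versus reversible}
The problem and the free energy method are presented in \cite[Chapter~IV]{Liggett}. Holley's theorem was extended to non-reversible dynamics by K\"unsch \cite{Kunsch}, and the low-dimensional argument was developed further by Jahnel and K\"oppl \cite{JK}. The closest negative results are the two mentioned above. Lammers and Toninelli \cite{LT} work on a regular tree with non-uniform couplings. Deuschel, K\"oppl, Steenbeck and Worschech \cite{DKSW} work on $\Z$ with unbounded spins and unbounded, inhomogeneous coefficients; their paper was our starting point. We know of no earlier example on $\Z^d$ with finitely many spin values that is translation-invariant, non-degenerate and of short range.

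\subsection{The plaquette model}
Contour arguments for this model, also known as the gonihedric Ising model, are due to Pietig and Wegner \cite{PW}. Energy barriers that grow with the size of a droplet were found by Shore, Holzer and Sethna \cite{SHS} in a related model, and were studied for plaquette interactions in \cite{LJE}. Lemma~\ref{lem:barrier} is a precise form of this known effect.

\subsection{Methods}
Deducing local equilibrium from small entropy production is the idea of \cite{GPV}. The bookkeeping in Section~\ref{sec:entropy} is in the spirit of Yau's relative entropy method \cite{Yau}. Lemma~\ref{lem:coupling} is the disagreement argument of van den Berg \cite{vdB}.

\section{Roadmap for the proofs}\label{sec:roadmap}

\subsection*{Notation}
We fix
\begin{equation}\label{eq:parameters}
 a=3p+10,\qquad b=5a+40,\qquad k\geq(a+21)b+1,\qquad K=52k,
\end{equation}
then $\beta$ large in terms of $k$, and finally a large integer $\ell_0$. For $j\geq0$ put
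\[
 \ell_j=K^j\ell_0,\qquad \kappa_j=\ell_j^{-a},\qquad \rho_j=\ell_j^{-(k-1)} .
\]
When the level $j$ is fixed we write $\ell=\ell_j$. Constants $C_0$ are absolute. Constants $C$ may depend on $p,k,\beta$ and $L_0$, but not on $\ell_0$, on the level or on the volume. A quantity is \emph{negligible} if it is $O(\ell^{-s})$ for every $s$, with the same uniformity.

Distances are taken in the maximum norm, and $B_r(x)\subset\Z^3$ is the ball of radius $r$. The kernel $\gamma_B$ resamples the spins in $B$ from their conditional Gibbs distribution. Kernels and generators act on measures from the right, and signed measures carry the total variation norm $\norm{\cdot}$. By $\mu$ we denote the plus phase of a single layer; it is only used for functions of $J$.

\subsection{Droplets with an address}
Two plaquettes are \emph{adjacent} if they are faces of the same unit cube. Let $Q\subset\Z^3$ be a cube with $\ell^3$ sites, and let $W(Q)$ be the set of the $12\ell$ plaquettes with exactly one site in $Q$. Flipping $Q$ in the all-plus configuration produces $J=W(Q)$. In a general configuration, let $\Gamma(Q)$ be the union of the connected components of $J$ that meet $W(Q)$, and let $M(Q)=|W(Q)\setminus J|$. We say that $Q$ is \emph{present} if
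\[
 M(Q)\leq\ell/2\qquad\text{and}\qquad|\Gamma(Q)|\leq12\ell+\ell/8 .
\]

A \emph{label} $\alpha=(j,x,y,w)$ consists of a level $j\geq0$, a site $(x,y)$ and an \emph{address} $w\in\{0,\dots,\ell_j-1\}^{k-1}$. With $w_0=0$, its cubes are
\[
 Q_i=x+(4i\ell+w_i)e_1+[0,\ell)^3,\qquad 0\leq i<k .
\]
Let $\hat A_\alpha$ be the event that all of them are present in layer $y$. The \emph{droplet} event $A_\alpha$ is the event that $\hat A_{(j,x,y,w')}$ occurs for $w'=w$ and for no other $w'$.

\begin{lemma}\label{lem:weight}
The event $A_\alpha$ depends only on the part of $J$ in $B_{4k\ell}(x)\times\{y\}$. Its probability $\bar q_\alpha:=\mu(A_\alpha)$ does not depend on $(x,y)$, and $|\log\bar q_\alpha+12k\beta\ell|\leq C_0k\ell$.
\end{lemma}

Put $B_\alpha=B_{5k\ell}(x)\times\{y\}$ and define
\[
 q_\alpha(\sigma)=\gamma_{B_\alpha}(\sigma,A_\alpha)>0,\qquad
 I_\alpha(\sigma,\cdot)=\gamma_{B_\alpha}(\sigma,\cdot\mid A_\alpha),\qquad
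 O_\alpha=\big\{|q_\alpha/\bar q_\alpha-1|\leq\e^{-\sqrt\ell}\big\}.
\]
Thus $I_\alpha$ inserts a droplet, and $O_\alpha$ says that the surroundings of $B_\alpha$ are ordinary. Note that $O_\alpha$ does not depend on the spins in $B_\alpha$. For $j\geq1$, the \emph{successor} of $\alpha$ is
\[
 \alpha^-=\big(j-1,\;x,\;y-(1,w-w^-),\;w^-\big),\qquad w^-=w\bmod\ell_{j-1},
\]
with the residue taken coordinatewise. We set $G_\alpha=O_\alpha\cap O_{\alpha^-}$ for $j\geq1$, and $G_\alpha=O_\alpha$ for $j=0$.

\subsection{The perturbation}
The family $L'$ contains two kinds of moves.

\emph{Resets.} For every integer $r\geq\ell_0$, every box $B_r(x)\times\{y\}$ is resampled by its kernel $\gamma$ at rate $r^{-b}$. This makes $L_0+L'$ non-degenerate.

\emph{Hops.} For every label $\alpha$ of level $j\geq1$ there is a hop with rates $c^+_\alpha+c^-_\alpha$. Its \emph{forward} and \emph{backward} parts are
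\[
 c^+_\alpha=\kappa_j\,\one_{A_\alpha\cap G_\alpha}\;\gamma_{B_\alpha}I_{\alpha^-},\qquad
 c^-_\alpha=\kappa_j\,\frac{q_\alpha}{q_{\alpha^-}}\,\one_{A_{\alpha^-}\cap G_\alpha}\;I_\alpha\gamma_{B_{\alpha^-}} .
\]
We call $B_\alpha$ the \emph{source} of the hop. The two boxes lie in different layers. If $\pi$ denotes their Gibbs distribution given the remaining spins, then
\begin{equation}\label{eq:db}
 \pi(\sigma)c^+_\alpha(\sigma,\sigma')
 =\frac{\kappa_j\one_{G_\alpha}}{q_{\alpha^-}}\,\one_{A_\alpha}(\sigma)\one_{A_{\alpha^-}}(\sigma')\,\pi(\sigma)\pi(\sigma')
 =\pi(\sigma')c^-_\alpha(\sigma',\sigma),
\end{equation}
so detailed balance holds. By Lemma~\ref{lem:weight},
\begin{equation}\label{eq:backward}
 c^-_\alpha(\sigma)\leq\kappa_j\,\e^{-\ell_j}\,\one_{A_{\alpha^-}}(\sigma).
\end{equation}

We combine all hops with the same pair of boxes into one move, called a \emph{bundle}. Droplet events in the same box are disjoint, so a bundle has total rate at most $2\kappa_j$. At each level the displacement $(1,w-w^-)$ takes only $K^{k-1}$ values. Hence
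\[
 \norm{L'}_p\leq C\sum_{r\geq\ell_0}r^{3+3p-b}+C\sum_{j\geq1}\ell_j^{3+3p-a}<\varepsilon
\]
for large $\ell_0$. The family $L'$ is shift-invariant.

\subsection{A driven system}
Fix a top level $N\geq2$, and put $n=\ell_N^{a+20}$, $X=B_n(0)$ and $V=[-4n,4n]^d$. Call a label \emph{aimed} if it belongs to one of the sets
\[
 \calZ_j=\big\{(j,x,(j,w),w)\colon x\in X,\ w\in\{0,\dots,\ell_j-1\}^{k-1}\big\},\qquad0\leq j\leq N .
\]
Then $|\calZ_j|=|X|/\rho_j$, and $\alpha\mapsto\alpha^-$ maps $\calZ_j$ onto $\calZ_{j-1}$ with fibres of size $\rho_{j-1}/\rho_j$.

Freeze the spins outside $V$ at $+1$. Keep the moves of $L_0$ with $T_m\subset V$, and the resets and hops whose boxes lie in $V$. Add, for each $\alpha\in\calZ_N$, an irreversible \emph{injection} with rates $\rho_N\one_{G_\alpha}I_\alpha$. The resulting generator $\calL$ is irreducible because of the resets. Let $\nu$ be its stationary law, and let $f>0$ be the density of $\nu$ with respect to the Gibbs measure $\mu_V$ in $V$ with plus boundary condition.

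The entropy production of a reversible move is $e_m:=-\nu(L_m\log f)\geq0$. The two central quantities are
\[
 E:=\frac1{|X|}\sum_{m\text{ not an aimed hop}}e_m,\qquad
 \psi_\alpha:=\kappa_j\,\nu(A_\alpha\cap G_\alpha\cap G_{\alpha^-}),\quad\alpha\in\calZ_j,\ j\geq1 .
\]
In $E$, bundles are split into their hops, and injections are not included. Thus $E<\infty$ is the dissipation outside the intended channel, and $\psi_\alpha$ is part of the forward flux through the hop $\alpha$. If no droplet were lost, this flux would be $\rho_j$. Each of the two quantities controls the other.

\begin{prop}[Little dissipation implies few losses]\label{prop:transport}
For $1\leq j\leq N$,
\[
 \frac1{|X|}\sum_{\alpha\in\calZ_j}(\rho_j-\psi_\alpha)_+\leq C\ell_j^{-3}\big(1+\sqrt E\big).
\]
\end{prop}

\begin{prop}[Few losses imply little dissipation]\label{prop:entropy}
We have
\[
 E\leq C\ell_0+\frac C{|X|}\sum_{j=2}^N\ell_j\sum_{\alpha\in\calZ_j}(\rho_j-\psi_\alpha)_+ .
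\]
\end{prop}

The square root in Proposition~\ref{prop:transport} is what breaks the feedback described in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The two propositions give $E\leq C\ell_0+C\sqrt E$, so $E\leq C\ell_0$ uniformly in $N$. For large $\ell_0$, Proposition~\ref{prop:transport} with $j=1$ now yields
\begin{equation}\label{eq:current}
 \sum_{\alpha\in\calZ_1}\nu(c_\alpha^+)\geq\sum_{\alpha\in\calZ_1}\psi_\alpha\geq|X|/2 .
\end{equation}
Let $\nu_N$ be the average of the translates of $\nu$ by $(x,0)$, $x\in X$, and let $\nu_\infty$ be a weak limit point as $N\to\infty$.

Let $g$ be local. For large $N$, no injection changes the spins on which these translates of $g$ depend. The total rate of the omitted moves that do change them tends to zero, uniformly in $x\in X$. Hence $\nu_N((L_0+L')g)\to0$. Since $(L_0+L')g$ is continuous, $\nu_\infty$ is stationary for $L_0+L'$.

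Now sum over the $\ell_1^{k-1}$ labels in $\calZ_1$ with $x=0$. By \eqref{eq:current} and \eqref{eq:backward},
\[
 \sum_\alpha\nu_\infty(c^+_\alpha)\geq\frac12>\ell_1^{k-1}\e^{-\ell_1}\geq\sum_\alpha\nu_\infty(c^-_\alpha).
\]
For a Gibbs measure the two outer sums agree, by \eqref{eq:db}. So $\nu_\infty$ is not Gibbs, and therefore not reversible.
\end{proof}

\section{Equilibrium estimates for the plaquette model}\label{sec:static}

In this section we work in a single layer.

\subsection{Contours}
Call a set of plaquettes \emph{closed} if, in each unit cube, it meets the three pairs of opposite faces in numbers of equal parity. The set $J(\sigma)$ is closed, since each of these parities is determined by the product of the eight spins. Connected components of closed sets are closed.

Conversely, every finite closed set arises from the all-plus configuration by flipping a unique finite set $S$. To construct it, put $u\in S$ if the parities of the unit cubes whose centres lie coordinatewise below $u$ have an odd sum. The parities along any axis-parallel line telescope. This shows that $S$ is finite and produces the given plaquettes. The bounding box of the closed set is that of $S$, enlarged by one in each direction.

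A \emph{contour} is a finite, connected, closed set. Two contours are \emph{compatible} if they neither overlap nor are adjacent. The \emph{gas} on a finite family $\calP$ of contours is the law on compatible subfamilies with weights $\prod_\xi\e^{-\beta|\xi|}$. Under plus boundary conditions on $B_r(x)$, the components of $J$ form the gas on all contours in $B_{r+1}(x)$.

In any gas, prescribed contours all occur with probability at most the product of their weights. At most $100^s$ connected sets of $s$ plaquettes contain a given plaquette. For a finite set $W$ of plaquettes and $\beta\geq5$, it follows that
\begin{equation}\label{eq:peierls}
 \sum\prod_\xi\e^{-\beta|\xi|}\leq\e^{-(\beta-5)t}\prod_{\xi\cap W\neq\emptyset}\big(1+\e^{-5|\xi|}\big)\leq\e^{-(\beta-5)t+C_0|W|},
\end{equation}
where the sum runs over families of contours that all meet $W$ and have total size at least $t$.

\begin{lemma}\label{lem:coupling}
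Let $U,U'\subset\Z^3$ be at distance $r\geq1$, and suppose that every contour in $\calP\triangle\calP'$ touches $U$. Then the gases on $\calP$ and $\calP'$ can be coupled so that their contours touching $U'$ agree with probability at least $1-\min(|U|,|U'|)\,\e^{-r}$.
\end{lemma}

\begin{proof}
Take independent samples. Condition on the contours of both samples in those connected clusters of their union that contain a contour of $\calP\triangle\calP'$. The remaining contours form two gases on the same family, so they may be taken equal. The coupling fails only if one cluster touches both $U$ and $U'$, and such a cluster has at least $r$ plaquettes. Each of its plaquettes belongs to one sample or to both. Hence a given site touches such a cluster with probability at most $12\sum_{s\geq r}(300\e^{-\beta})^s\leq\e^{-r}$.
\end{proof}

In particular, the law of $J$ under plus boundary conditions converges to a shift-invariant limit $\mu$. It is invariant under the kernels $\gamma_B$, and the preceding estimates apply to it as the gas on all contours.

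\subsection{The energy barrier}

\begin{lemma}\label{lem:barrier}
If $Q$ is a cube of side $\ell$ and $M(Q)\leq\ell/2$, then $|\Gamma(Q)|\geq12\ell+M(Q)/2$.
\end{lemma}

\begin{proof}
Write $M=M(Q)$. We may assume that $\Gamma=\Gamma(Q)$ is finite; let $S$ be the corresponding set of flipped spins. Every plaquette lies in exactly one axis-parallel lattice plane. The plaquettes of $\Gamma$ in a plane are the \emph{corners} of the slice of $S$, that is, the plaquettes with an odd number of sites in $S$. A finite planar set is determined by its corners, and it has an even number of them in each row and each column. So it has at least six corners unless it is a rectangle or empty.

Each of the $3\ell$ planes that meet $Q$ contains four plaquettes of $W(Q)$. Call such a plane \emph{deficient} if one of these is missing from $\Gamma$. There are between $M/4$ and $M$ deficient planes. If each of them contains at least six corners, then $|\Gamma|\geq12\ell+M/2$.

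Otherwise, in one of these planes the slice of $S$ is a rectangle, possibly empty, that differs from the slice of $Q$. It then differs from that square in all $\ell$ rows or in all $\ell$ columns of the square. So there are $\ell$ parallel planes meeting $Q$ in which the slices of $S$ and $Q$ differ. At least $\ell-M$ of them are not deficient, and each of those has at least two corners outside $W(Q)$. Therefore $|\Gamma|\geq12\ell-M+2(\ell-M)\geq12\ell+M/2$.
\end{proof}

Consequently, if $Q$ is present, then
\begin{equation}\label{eq:present}
 M(Q)\leq\ell/4,\qquad|\Gamma(Q)|\geq12\ell,\qquad|\Gamma(Q)\setminus W(Q)|\leq3\ell/8 .
\end{equation}
In particular, $\Gamma(Q)$ stays within distance $3\ell/8$ of $W(Q)$. The cubes $Q_i$ of a label are at least $2\ell$ apart, so on $\hat A_\alpha$ the sets $\Gamma(Q_i)\cup W(Q_i)$ are at least $\ell$ apart.

\subsection{Stability of droplets}
Fix $\alpha=(j,x,y,w)$. A \emph{small modification} changes some spins, possibly none, in a single cube of side at most $\ell^{1/4}$. Let $\calB$ be the event that, for some cube $Q'\subset B_{\ell^3}(x)$ of side $\ell$, the components of $J$ meeting $W(Q')\cup\bigcup_iW(Q_i)$ have total size larger than $12k\ell+\ell/8$. This event has two properties.

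\begin{enumerate}[(a)]
\item \emph{A small modification of a configuration in $\hat A_\alpha$ lies in $\hat A_\alpha\cup\calB$.} Indeed, it affects at most one $\Gamma(Q_i)$, and the others remain separate unions of components. It changes $M(Q_i)$ by less than $\ell/4$. By \eqref{eq:present}, $Q_i$ can cease to be present only if $|\Gamma(Q_i)|>12\ell+\ell/8$.
\item \emph{If $\alpha'=(j,x',y,w')\neq\alpha$ and $|x'-x|\leq11k\ell^2$, then $\hat A_\alpha\cap\hat A_{\alpha'}\subset\calB$.} Indeed, some cube $Q'$ of $\alpha'$ is none of the $Q_i$. The set $W(Q')$ meets $\Gamma(Q_i)\cup W(Q_i)$ for at most one $i$, and the $4\ell$ plaquettes around one face of $Q'$ are not in $W(Q_i)$. By \eqref{eq:present}, at least $3\ell$ of them belong to $J\setminus\Gamma(Q_i)$.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:weight}]
Locality follows from \eqref{eq:present}, and independence of $(x,y)$ from the shift invariance of $\mu$. By \eqref{eq:peierls} and \eqref{eq:present}, $\mu(\hat A_\alpha)\leq\e^{-12k\beta\ell+C_0k\ell}$. The probability that all $W(Q_i)$ occur as contours is at least $\e^{-12k\beta\ell}\prod_\xi(1+\e^{-\beta|\xi|})^{-1}$, where the product runs over the contours incompatible with one of them. This gives $\mu(\hat A_\alpha)\geq\e^{-12k\beta\ell-C_0k\ell}$. By \eqref{eq:peierls} again, if $\beta/k$ is large,
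\begin{equation}\label{eq:B}
 \mu(\calB)\leq C\ell^9\,\e^{-(\beta-5)(12k+1/8)\ell+C_0k\ell}\leq\e^{-\ell}\mu(\hat A_\alpha).
\end{equation}
Finally, $\hat A_\alpha\setminus A_\alpha\subset\calB$ by (b).
\end{proof}

Let $A^\circ_\alpha$ be the event that
\begin{enumerate}[(1)]
\item every small modification of the configuration lies in $A_\alpha\cap O_\alpha$, and
\item $A_{\alpha'}$ fails for all $\alpha'=(i,x',y,w')\neq\alpha$ with $\ell^{1/5}<\ell_i\leq\ell^2$ and $|x'-x|\leq11k\ell^2$.
\end{enumerate}
Define
\[
 \zeta_\alpha(\sigma):=1-I_\alpha(\sigma,A_\alpha^\circ).
\]
This is a function of the part of $J$ in $B_{\ell^3}(x)$, with values in $[0,1]$. It equals $1$ off $O_\alpha$.

\begin{lemma}\label{lem:quiet}
The expectation $\mu(\zeta_\alpha)$ is negligible.
\end{lemma}

\begin{proof}
We drop the index $\alpha$. Under $\mu(\cdot\mid\hat A)$, condition on the sets $\Gamma(Q_i)$. The remaining contours form a gas from which only contours touching $B_{4k\ell}(x)$ are excluded. By Lemma~\ref{lem:coupling} and \eqref{eq:B}, we can couple $\mu(\cdot\mid A)$ and $\mu$ so that, with probability at least $1-\e^{-\ell/2}$, they differ only by contours inside $B_\alpha$. Such contours do not affect $q$. With $s=\operatorname{sign}(q-\bar q)$ we obtain
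\begin{equation}\label{eq:q}
 \norm{\mu I-\mu(\cdot\mid A)}=\mu\big(|q/\bar q-1|\big)=\mu(s\mid A)-\mu(s)\leq2\e^{-\ell/2}.
\end{equation}
The first equality holds because $\mu I=(\one_A/q)\mu$. It remains to show that (1) and (2) fail with negligible probability under $\mu(\cdot\mid A)$.

By \eqref{eq:q} and Markov's inequality, $\mu(A\setminus O)=\mu(q\one_{O^c})\leq\e^{-\ell/3}\bar q$. If a configuration in $A$ violates (1), then by (a) and (b) one of its small modifications lies in $\calB\cup(A\setminus O)$. There are at most $\e^{C\ell^{3/4}}$ relevant sets of flipped spins, and flipping one of them changes probabilities by a factor of at most $\e^{C\ell^{3/4}}$. With \eqref{eq:B}, this settles (1).

Condition (2) involves polynomially many labels, so it suffices to treat one. For $i=j$ use (b). For $i>j$, Lemma~\ref{lem:weight} gives $\mu(A_{\alpha'})\leq\e^{-\ell}\bar q$. For $i<j$, erase the contours forming the $k$ sets $\Gamma$ of $\alpha'$. Their total size lies between $12k\ell_i$ and $13k\ell_i\leq\ell/4$, so by \eqref{eq:present} the configuration stays in $\hat A$. By \eqref{eq:peierls}, $\mu(A\cap A_{\alpha'})\leq\e^{-\ell_i}\mu(\hat A)$, which is enough because $\ell_i>\ell^{1/5}$.
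\end{proof}

\subsection{Arbitrary boundary conditions}
A boundary condition may force long defects through a box, but these can spoil only a small fraction of it. We fix $j,y,w$ and write $\zeta_x$ for $\zeta_{(j,x,y,w)}$.

\begin{lemma}\label{lem:boundary}
Let $R=\ell^{a+20}$. For every $x_0\in\Z^3$ and every configuration $\sigma$,
\[
 \frac1{|B_{R/2}|}\sum_{x\in B_{R/2}(x_0)}(\gamma_{B_R(x_0)}\zeta_x)(\sigma)\leq C\ell^{-a-11}.
\]
\end{lemma}

\begin{proof}
Sample the spins in $B_R(x_0)$. Let $Y$ be the total size of the contours of size at least $\ell$ when these spins are extended by $+1$. For the plus boundary condition,
\[
 \mathbb E\,\e^Y\leq\prod_{\xi\subset B_{R+1}(x_0),\,|\xi|\geq\ell}\big(1+\e^{-(\beta-1)|\xi|}\big)\leq\exp(CR^3\e^{-\ell})\leq C .
\]
Changing the boundary condition changes probabilities by a factor of at most $\e^{CR^2}$. By Jensen's inequality, $\mathbb EY\leq CR^2$ for every $\sigma$. Call $x$ \emph{spoilt} if a component of $J$ of size at least $\ell$ touches $B_{3\ell^3}(x)$. The expected fraction of spoilt $x\in B_{R/2}(x_0)$ is at most $C\ell^9/R=C\ell^{-a-11}$.

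Now fix $x$ and condition on the components of $J$ that are not contained in $B_{2\ell^3}(x)$. The other components form a gas. If none of the conditioned components spoils $x$, this gas admits all contours in $B_{2\ell^3-2\ell}(x)$. The conditional expectation of $\zeta_x$ is then negligible, by Lemmas~\ref{lem:coupling} and~\ref{lem:quiet}.
\end{proof}

\section{The transport of droplets}\label{sec:transport}

We now prove Proposition~\ref{prop:transport}. The idea is that a freshly inserted droplet sees the law
\[
 \nu_\alpha:=\nu I_\alpha,
\]
that this law barely changes while the droplet waits, and that the hop turns it into approximately $\nu_{\alpha^-}$. All errors can then be estimated under $\nu$ itself, without conditioning on the rare event that a droplet is there. We write $\langle\cdot\rangle_j$ for the average over $\alpha\in\calZ_j$.

\subsection{Local equilibrium}
For a reversible move put $F=\nu(\sigma)c_m(\sigma,\sigma')$ and $F'=\nu(\sigma')c_m(\sigma',\sigma)$. Then $e_m=\frac12\sum_{\sigma,\sigma'}(F-F')\log(F/F')$. Since $(F-F')^2/(F+F')\leq\frac12(F-F')\log(F/F')$, the Cauchy--Schwarz inequality gives
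\begin{equation}\label{eq:pinsker}
 \norm{\nu L_m}\leq\sum_{\sigma,\sigma'}|F-F'|\leq\sqrt{2\norm{c_m}e_m}.
\end{equation}
If $m$ is the reset of a box $B$ of radius $r$, this reads
\begin{equation}\label{eq:reset}
 \norm{\nu-\nu\gamma_B}\leq\sqrt{2r^be_m}.
\end{equation}
Let $R=\ell^{a+20}$. By \eqref{eq:parameters}, $(R^b\rho_j)^{1/2}\leq\ell^{-b/2}\leq\ell^{-a-20}$. Apply Lemma~\ref{lem:boundary} and \eqref{eq:reset} to the boxes $B_R(x_0)\times\{(j,w)\}$ with $x_0\in B_{2n}(0)$. Averaging over $x_0$ and $w$, and using Cauchy--Schwarz, we find for $0\leq j\leq N$ that
\begin{equation}\label{eq:zeta}
 \langle\nu(\zeta_\alpha)\rangle_j\leq C\ell^{-a-11}+C(R^b\rho_jE)^{1/2}\leq C\ell^{-a-11}\big(1+\sqrt E\big).
\end{equation}

\subsection{A waiting droplet}
Fix $\alpha=(j,x,y,w)\in\calZ_j$ with $j\geq1$. Let $L^+_\alpha$ be the generator with rates $c_\alpha^+$, and put $\calL_\alpha=\calL-L^+_\alpha$. Let $c_\alpha^{\rm in}$ denote the rates of the \emph{arrivals} at $\alpha$. These are the injection at $\alpha$ if $j=N$, and otherwise the forward hops of the labels in $\calZ_{j+1}$ with successor $\alpha$.

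\begin{lemma}\label{lem:waiting}
For $1\leq j\leq N$,
\[
 \big\langle\,\norm{\nu_\alpha\calL_\alpha}+\nu_\alpha(c^{\rm in}_\alpha)+\norm{\nu-\nu\gamma_{B_\alpha}}\,\big\rangle_j\leq C\ell^{-a-3}\big(1+\sqrt E\big).
\]
\end{lemma}

\begin{proof}
Call a move or an injection \emph{near} if it reads or changes a spin in $B_{5k\ell+1}(x)\times\{y\}$. All others commute with $I_\alpha$. Since $\nu\calL=0$,
\begin{equation}\label{eq:commutator}
 \nu_\alpha\calL_\alpha=\sum_{m\text{ near}}\big(\nu_\alpha L_m-\nu L_mI_\alpha\big)-\nu L^+_\alpha I_\alpha,
\end{equation}
where the forward part of the hop $\alpha$ is left out of the sum.

A near move is \emph{small} if it belongs to $L_0$, is a reset of radius at most $\ell^{1/5}$, or is a bundle of level $i$ with $\ell_i\leq\ell^{1/5}$. There are at most $C\ell^4$ small moves. None of them contains an aimed hop, because the first coordinate of $y$ is $j$. A near bundle of level $i$ is \emph{medium} if $\ell^{1/5}<\ell_i\leq\ell^2$.

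Let $\mathcal M(\alpha)$ consist of the small moves, the resets of the sources of the medium bundles, and the resets of $B_{6k\ell}(x)\times\{y'\}$ for all layers $y'$ met by a small move. This set has at most $C\ell^7$ elements. Each move belongs to $\mathcal M(\alpha)$ for at most $C\ell^7$ labels $\alpha\in\calZ_j$, since there are only $K^{k-1}$ displacements per level. Hence
\begin{equation}\label{eq:D}
 D_\alpha:=R^{b/2}\sum_{m\in\mathcal M(\alpha)}\sqrt{e_m}
 \quad\text{satisfies}\quad
 \langle D_\alpha\rangle_j\leq C\ell^7(R^b\rho_jE)^{1/2}\leq C\ell^{-a-13}\sqrt E .
\end{equation}

\emph{Small moves.} By \eqref{eq:pinsker}, $\norm{\nu L_m}\leq CD_\alpha$. To bound $\norm{\nu_\alpha L_m}$, let $\tilde\nu$ be obtained from $\nu$ by resampling $B_{6k\ell}(x)\times\{y'\}$ in each layer $y'$ met by $m$. By \eqref{eq:reset}, $\norm{\nu-\tilde\nu}\leq CD_\alpha$. The measure $\tilde\nu$ is reversible for $L_m$, and $\tilde\nu I_\alpha=h\tilde\nu$ with $h=\one_{A_\alpha}/q_\alpha$. Therefore
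\[
 \norm{\tilde\nu I_\alpha L_m}=\tilde\nu(|L_mh|)
 \leq2\sum_{\sigma\in A_\alpha}\sum_{\sigma'}(\tilde\nu I_\alpha)(\sigma)\,c_m(\sigma,\sigma')\Big(1-\frac{h(\sigma')}{h(\sigma)}\Big)_+ .
\]
In layer $y$, the move makes a small modification. So for $\sigma\in A^\circ_\alpha$ the last factor is at most $2\e^{-\sqrt\ell}$, and we conclude that
\[
 \norm{\nu_\alpha L_m}\leq C\big(\nu(\zeta_\alpha)+D_\alpha+\e^{-\sqrt\ell}\big).
\]

For all other terms of \eqref{eq:commutator}, and for the arrivals, it suffices to bound the mean jump rates under $\nu$ and under $\nu_\alpha$.

\emph{Medium bundles.} Their backward parts have negligible total rate, by \eqref{eq:backward}. The total forward rate from a given source $B$ of level $i$ is at most $\kappa_i\one_{\mathcal A}$, where $\mathcal A=\bigcup_{\alpha'\colon B_{\alpha'}=B}(A_{\alpha'}\cap O_{\alpha'})$. By the definition of $O_{\alpha'}$,
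\[
 \nu(\mathcal A)\leq\norm{\nu-\nu\gamma_B}+2\sum_{\alpha'\colon B_{\alpha'}=B}\bar q_{\alpha'},
\]
and the last sum is negligible. Under $\nu$, the total forward rate, including that of $L^+_\alpha$, is thus at most $CD_\alpha$ plus a negligible term. The same holds under $\nu_\alpha$ for sources outside layer $y$, because $I_\alpha$ does not change other layers. For sources in layer $y$, all forward rates except $c^+_\alpha$ vanish on $A_\alpha^\circ$, by condition (2). Their total mean under $\nu_\alpha$ is therefore at most $C\sum_i(\ell+\ell_i)^3\kappa_i\,\nu(\zeta_\alpha)\leq C\ell^3\nu(\zeta_\alpha)$.

\emph{The remaining terms.} The near resets of radius larger than $\ell^{1/5}$, the near bundles with $\ell_i>\ell^2$, and the near injections have total rate at most
\[
 C\sum_{r>\ell^{1/5}}(\ell+r)^3r^{-b}+C\sum_{i\colon\ell_i>\ell^2}\ell_i^{3-a}+C\ell^3\rho_j\leq C\ell^{-a-4}.
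\]
Here we used that injections are near only if $j\geq N-1$.

Every arrival is an injection or a medium forward hop from another layer, and $B_\alpha$ is the source of a medium bundle. So the quantity averaged in the lemma is at most $C\ell^4(\nu(\zeta_\alpha)+D_\alpha)+C\ell^{-a-4}$. Now apply \eqref{eq:zeta} and \eqref{eq:D}.
\end{proof}

\subsection{Following a droplet}

\begin{proof}[Proof of Proposition~\ref{prop:transport}]
Fix $j$. We decorate the process with markers, which sit on aimed labels and do not influence the spins. Every arrival at $\alpha$ first deletes any marker at $\alpha$. An injection at $\alpha$ then creates a marker there. At a forward hop of $\alpha$, the marker at $\alpha$, if there is one, moves to $\alpha^-$ if $G_{\alpha^-}$ holds and is deleted otherwise. A marker that reaches level $j-1$ is \emph{successful} and is removed. There is never more than one marker on a label.

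A single marker and the spins together form a Markov chain. Let $u_\alpha(\sigma)$ be the probability of success when this chain starts from $(\alpha,\sigma)$, so that $u_\alpha\equiv1$ at level $j-1$. For $\alpha\in\calZ_i$ with $i\geq j$,
\[
 0=\calL_\alpha u_\alpha(\sigma)
 +\sum_{\sigma'}c^+_\alpha(\sigma,\sigma')\big[\one_{G_{\alpha^-}}u_{\alpha^-}(\sigma')-u_\alpha(\sigma)\big]
 -\sum_{\sigma'}c^{\rm in}_\alpha(\sigma,\sigma')u_\alpha(\sigma').
\]
We integrate this identity against $\nu_\alpha$, which is concentrated on $A_\alpha$. The events $G_\alpha$ and $G_{\alpha^-}$ do not depend on the spins in $B_\alpha\cup B_{\alpha^-}$, and $I_\alpha\gamma_{B_\alpha}=\gamma_{B_\alpha}$. Hence the middle term integrates to
\[
 \kappa_i\,\big((\one_{G_\alpha\cap G_{\alpha^-}}\nu)\gamma_{B_\alpha}I_{\alpha^-}\big)(u_{\alpha^-})-\kappa_i\,\nu_\alpha(\one_{G_\alpha}u_\alpha).
\]
Put $U_\alpha=\nu_\alpha(u_\alpha)$. Since $0\leq u_\alpha\leq1$, we get
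\[
 |U_\alpha-U_{\alpha^-}|\leq\frac{\norm{\nu_\alpha\calL_\alpha}+\nu_\alpha(c^{\rm in}_\alpha)}{\kappa_i}
 +\norm{\nu-\nu\gamma_{B_\alpha}}+2\nu\big(G_\alpha^c\cup G_{\alpha^-}^c\big).
\]
Recall that $\nu(O_{\alpha'}^c)\leq\nu(\zeta_{\alpha'})$ for every label $\alpha'$, and that the successor map preserves uniform distributions. By Lemma~\ref{lem:waiting} and \eqref{eq:zeta}, the right-hand side has average at most $C\ell_i^{-3}(1+\sqrt E)$. Summing over $j\leq i\leq N$ and using \eqref{eq:zeta} once more gives
\begin{equation}\label{eq:success}
 \big\langle\nu(\one_{G_\alpha}I_\alpha u_\alpha)\big\rangle_N\geq1-C\ell_j^{-3}\big(1+\sqrt E\big).
\end{equation}

For $\alpha\in\calZ_j$ let $\psi^*_\alpha=\rho_N\sum_{\alpha'}\nu(\one_{G_{\alpha'}}I_{\alpha'}u_{\alpha'})$, where the sum runs over the $\rho_j/\rho_N$ labels $\alpha'\in\calZ_N$ that lead to $\alpha$. Clearly $\psi^*_\alpha\leq\rho_j$. Start the spins from $\nu$, without markers. Then $t\psi_\alpha^*$ is the expected number of markers created by time $t$ that eventually succeed through $\alpha$. Each success uses its own forward hop of $\alpha$, made on the event $G_{\alpha^-}$, and the number of markers alive at time $t$ is bounded. Letting $t\to\infty$ shows that $\psi^*_\alpha\leq\psi_\alpha$. Thus $(\rho_j-\psi_\alpha)_+\leq\rho_j-\psi_\alpha^*$, and the claim follows from \eqref{eq:success} by summing over $\calZ_j$.
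\end{proof}

\section{The entropy balance}\label{sec:entropy}

The injections supply free energy at a rate of order $\ell_N|X|$, which is unbounded relative to $|X|$. We show that, apart from the losses, the aimed hops dissipate all but $C\ell_0|X|$ of it.

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
For $\alpha\in\calZ_j$ with $j\geq1$ put
\[
 \phi_\alpha=\nu(c_\alpha^+)=\kappa_j\nu(A_\alpha\cap G_\alpha)\leq1,\qquad
 \theta_\alpha=\log\frac{\rho_j}{\kappa_j\bar q_\alpha},
\]
and for $j\geq2$ put $\Delta_\alpha=\theta_\alpha-\theta_{\alpha^-}$. By Lemma~\ref{lem:weight}, both $\theta_\alpha$ and $\Delta_\alpha$ lie in $[\ell_j,C\ell_j]$. Let $L_\alpha^{\rm inj}$ be the generator of the injection at $\alpha$. The identity $\nu(\calL\log f)=0$ reads
\begin{equation}\label{eq:balance}
 |X|E=\sum_{\alpha\in\calZ_N}\nu(L^{\rm inj}_\alpha\log f)-\sum_{j=1}^N\sum_{\alpha\in\calZ_j}e_\alpha,
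\end{equation}
where $e_\alpha$ is the entropy production of the hop $\alpha$. Below, $\epsilon_j$ denotes a negligible quantity at level $j$.

\emph{Injections.} Use $\log t\leq\theta_\alpha+t\e^{-\theta_\alpha}$ with $t=f(\sigma')/f(\sigma)$. Since $(\one_{G_\alpha}\mu_V)I_\alpha=(\one_{A_\alpha\cap G_\alpha}/q_\alpha)\mu_V$, we obtain
\begin{equation}\label{eq:injection}
 \nu(L^{\rm inj}_\alpha\log f)\leq\rho_N\theta_\alpha+\kappa_N\,\nu\big(\one_{A_\alpha\cap G_\alpha}\,\bar q_\alpha/q_\alpha\big)\leq\rho_N\theta_\alpha+\phi_\alpha+\epsilon_N .
\end{equation}

\emph{Hops.} The function $\Phi(s,t)=(s-t)\log(s/t)$ is convex and homogeneous of degree one. It therefore dominates its tangent planes:
\begin{equation}\label{eq:tangent}
 \Phi(s,t)\geq(\Delta+1-\e^{-\Delta})\,s-(\e^\Delta+\Delta-1)\,t\qquad\text{for all }\Delta\in\mathbb R .
\end{equation}
In particular, $\Phi(s,t)\geq s-3t$. By \eqref{eq:db},
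\[
 e_\alpha=\sum_{\sigma,\sigma'}\Phi\big(\nu(\sigma)c^+_\alpha(\sigma,\sigma'),\,\nu(\sigma')c^-_\alpha(\sigma',\sigma)\big).
\]
For $j=1$, the bound $\Phi(s,t)\geq s-3t$ and \eqref{eq:backward} give
\begin{equation}\label{eq:last}
 e_\alpha\geq\phi_\alpha-\epsilon_1 .
\end{equation}
For $j\geq2$, we split the sum according to the event $G_{\alpha^-}$, which the hop preserves. Off this event, the same argument gives a contribution of at least $\phi_\alpha-\psi_\alpha-\epsilon_j$. On it, the forward flux is $\psi_\alpha$ and the backward flux is at most
\[
 (1+\epsilon_j)\,\kappa_j\frac{\bar q_\alpha}{\bar q_{\alpha^-}}\,\nu(A_{\alpha^-}\cap G_{\alpha^-})
 =(1+\epsilon_j)\,\e^{-\Delta_\alpha}\frac{\rho_j}{\rho_{j-1}}\,\phi_{\alpha^-}.
\]
Applying \eqref{eq:tangent} with $\Delta=\Delta_\alpha$ and adding the two contributions, we find
\begin{equation}\label{eq:hop}
 e_\alpha\geq\Delta_\alpha\psi_\alpha+\phi_\alpha-\frac{\rho_j}{\rho_{j-1}}\,\phi_{\alpha^-}-\epsilon_j .
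\end{equation}

\emph{Summation.} Insert \eqref{eq:injection}, \eqref{eq:last} and \eqref{eq:hop} into \eqref{eq:balance}. Each label in $\calZ_{j-1}$ is the successor of $\rho_{j-1}/\rho_j$ aimed labels, so all the terms $\phi_\alpha$ cancel. The errors add up to at most $C|X|$, because $|\calZ_j|=|X|\ell_j^{k-1}$. Hence
\begin{align*}
 |X|E&\leq C|X|+\sum_{\alpha\in\calZ_N}\rho_N\theta_\alpha-\sum_{j=2}^N\sum_{\alpha\in\calZ_j}\Delta_\alpha\psi_\alpha\\
 &=C|X|+\sum_{\alpha\in\calZ_1}\rho_1\theta_\alpha+\sum_{j=2}^N\sum_{\alpha\in\calZ_j}\Delta_\alpha(\rho_j-\psi_\alpha).
\end{align*}
The sum over $\calZ_1$ is at most $C\ell_0|X|$, and $0\leq\Delta_\alpha\leq C\ell_j$. This proves the proposition and completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\section{Low dimensions and shift-invariant measures}\label{sec:HS}

\begin{proof}[Proof of Proposition~\ref{prop:HS}]
We follow \cite{HS}; here $C$ depends on $H$ and $L$. Enlarge each $T_m$ by the range of $H$. Let $\Lambda_n=[-n,n]^d$, and let $\nu_n$ be the marginal of $\nu$ on $\Lambda_n$. It is strictly positive, by stationarity and non-degeneracy. Put $g_n=\log\nu_n+H_n$, where $H_n$ collects the interactions inside $\Lambda_n$. For a move $m$, let $n_-$ be the first $n$ such that $\Lambda_n$ meets $T_m$, and $n_+$ the first such that $\Lambda_n$ contains it.

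For $n\geq n_+$, the quantity $e_m^{(n)}:=-\nu(L_mg_n)$ is the entropy production of $m$ for the marginal $\nu_n$. It is non-negative and, by the convexity of $\Phi$, increases with the volume. Put $a_m=e_m^{(n_+)}$ and $E_n=\sum_{m\colon n_+\leq n}e_m^{(n)}$.

Let now $n_-\leq n<n_+$, and let $Y(\sigma)\geq0$ be the largest increase of $g_n$ under a change of the spins in $T_m$. Then $\nu(\e^Y)\leq\e^{C|T_m|}$, so $\nu(Y^2)\leq C|T_m|^2$. With the fluxes $F,F'$ computed on $\Lambda_{n_+}$, we have $\nu(L_mg_n)\leq\sum(F-F')_+Y$ and $\sum(F-F')_+^2/F\leq a_m$. Stationarity and Cauchy--Schwarz give
\[
 E_n\leq C\sum_{m\colon n_-\leq n<n_+}|T_m|\min\big(\norm{c_m},\sqrt{\norm{c_m}a_m}\big).
\]

Let $(\chi_n)$ be non-increasing, equal to $1$ for $n\leq r$, and eventually zero. Put $\delta_m=\chi_{n_-}-\chi_{n_+}$. Multiplying by $\chi_n^2-\chi_{n+1}^2$ and summing over $n$ yields
\[
 S:=\sum_n(\chi_n^2-\chi_{n+1}^2)E_n\leq C\sum_m|T_m|\Big(2\chi_{n_+}\delta_m\sqrt{\norm{c_m}a_m}+\delta_m^2\norm{c_m}\Big).
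\]
The sum $S$ is finite and dominates both $E_r$ and $\sum_m\chi_{n_+}^2a_m$. By Cauchy--Schwarz,
\[
 E_r\leq S\leq C\sum_m\norm{c_m}|T_m|^2\delta_m^2\leq C\norm{L}_4\sum_n(n+1)^{d-1}(\chi_n-\chi_{n+1})^2 .
\]
For the last step, note that $\delta_m^2\leq\diam T_m\sum_{n_-\leq n<n_+}(\chi_n-\chi_{n+1})^2$. Moreover, at most $C(n+1)^{d-1}|T_m|\diam T_m$ translates of $m$ satisfy $n_-\leq n<n_+$, while exactly $|T_m|$ translates contain the origin.

If $d\leq2$, then $\sum_n(n+1)^{1-d}=\infty$, so the right-hand side can be made arbitrarily small and $E_r=0$ for all $r$. In any dimension, a linear cut-off gives $E_r\leq Cr^{d-2}$. If $\nu$ is shift-invariant and some $e^{(n)}_m$ is positive, then $E_r$ grows like $r^d$, which is impossible. In both cases every $e_m^{(n)}$ vanishes. So $\nu$ is reversible, and hence a Gibbs measure.
\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{vdB} J.~van den Berg, \emph{A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet}, Comm. Math. Phys. \textbf{152} (1993).

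\bibitem{DKSW} J.-D.~Deuschel, J.~K\"oppl, Y.~Steenbeck and T.~Worschech, \emph{On the stationary measures of the critical Ornstein--Uhlenbeck process}, arXiv preprint (2026).

\bibitem{GPV} M.~Z.~Guo, G.~C.~Papanicolaou and S.~R.~S.~Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions}, Comm. Math. Phys. \textbf{118} (1988).

\bibitem{Holley} R.~Holley, \emph{Free energy in a Markovian model of a lattice spin system}, Comm. Math. Phys. \textbf{23} (1971).

\bibitem{HS} R.~Holley and D.~Stroock, \emph{In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state}, Comm. Math. Phys. \textbf{55} (1977).

\bibitem{JK} B.~Jahnel and J.~K\"oppl, \emph{On the long-time behaviour of reversible interacting particle systems in one and two dimensions}, Probab. Math. Phys. (2025).

\bibitem{Kunsch} H.~K\"unsch, \emph{Non reversible stationary measures for infinite interacting particle systems}, Z. Wahrsch. Verw. Gebiete \textbf{66} (1984).

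\bibitem{LT} P.~Lammers and F.~Toninelli, \emph{Non-reversible stationary states for majority voter and Ising dynamics on trees}, Electron. J. Probab. \textbf{29} (2024), arXiv:2211.01033.

\bibitem{Liggett} T.~M.~Liggett, \emph{Interacting Particle Systems}, Springer, 1985.

\bibitem{LJE} A.~Lipowski, D.~Johnston and D.~Espriu, \emph{Slow dynamics of Ising models with energy barriers}, Phys. Rev. E \textbf{62} (2000), arXiv:cond-mat/0004466.

\bibitem{PW} R.~Pietig and F.~Wegner, \emph{Low temperature expansion of the gonihedric Ising model}, Nucl. Phys. B \textbf{525} (1998), arXiv:hep-lat/9712002.

\bibitem{SHS} J.~D.~Shore, M.~Holzer and J.~P.~Sethna, \emph{Logarithmically slow domain growth in nonrandomly frustrated systems: Ising models with competing interactions}, Phys. Rev. B \textbf{46} (1992).

\bibitem{Yau} H.-T.~Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. \textbf{22} (1991).

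\end{thebibliography}

\end{document}
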